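\documentclass[11pt,letterpaper]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\DeclareMathOperator*{\E}{\mathbb{E}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\bits}{\{0,1\}}
\newcommand{\norm}[1]{\lVert #1\rVert}
\newcommand{\op}{\mathrm{op}}
\newcommand{\cc}{\mathrm{cc}}
\newcommand{\dt}{\mathrm{dt}}
\newcommand{\IP}{\mathrm{IP}}
\newcommand{\NP}{\mathsf{NP}}
\newcommand{\SBP}{\mathsf{SBP}}
\newcommand{\WAPP}{\mathsf{WAPP}}
\newcommand{\PostBPP}{\mathsf{PostBPP}}
\newcommand{\prt}{\mathrm{prt}}
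\newcommand{\eps}{\varepsilon}

\title{Rectangles Are Nonnegative Juntas for Constant-Size Gadgets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Lifting theorems convert query lower bounds into communication lower bounds by composing a function on $n$ bits with a two-party gadget. For nondeterministic communication, and for the rectangle-based bounds on randomized communication, they rest on the junta theorem of G\"o\"os, Lovett, Meka, Watson and Zuckerman. That theorem uses a gadget on $\Theta(\log n)$ bits, and its authors asked whether a constant number of bits is enough.

We show that five bits are enough. Take the inner product of two nonzero vectors in $\F_2^5$ as the gadget. For every $n$, the probability of any rectangle, conditioned on the $n$ gadget outputs being $z$, is \emph{exactly} a nonnegative combination of conjunctions in $z$. At every $z$, the conjunctions of width more than $d$ contribute at most $3^{-d/2}$. The same holds, with a rate determined by the discrepancy, for every gadget whose discrepancy is below an absolute constant. This gives constant-gadget lifting theorems for $\NP$, $\SBP$, $\WAPP$, $\PostBPP$ and the partition bound that apply to all partial functions.

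Our proof has a parallel in the treatment of nonnegative factors in the work of Brown-Cohen and Raghavendra on random CSPs, where pieces are charged to a background measure and positivity comes from second moments. We work one coordinate at a time, with no loss per coordinate and no union bound.
\end{abstract}

\section{Introduction}

Lower bounds for decision trees are often easy to prove, while lower bounds for communication protocols are often the ones we need. Lifting theorems derive the second kind from the first. They are behind progress on monotone circuits \cite{RM99}, on the clique versus independent set problem \cite{Goo15}, and on the size of linear programs \cite{KMR17}. Each such theorem replaces every input bit by a small two-party function, and the size of that function is paid for in every application. This paper shows that, for a large family of lower bound methods, the size can be an absolute constant.

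\paragraph{Composed functions.}
A \emph{gadget} is a function $g\colon X\times Y\to\bits$. Let $f$ be a possibly partial Boolean function on $\bits^n$. In the composed problem $f\circ g^n$, Alice holds $x\in X^n$, Bob holds $y\in Y^n$, and they must evaluate $f$ at
\[
z=g^n(x,y)=(g(x_1,y_1),\dots,g(x_n,y_n)).
\]
They can always run a query algorithm for $f$. A lifting theorem says that they cannot do much better. Our running example is the inner product gadget $\IP_b(x,y)=\langle x,y\rangle$ on $\F_2^b\times\F_2^b$.

\paragraph{Rectangles and conical juntas.}
The acceptance probability of a protocol is a nonnegative combination of rectangles $A\times B$. The acceptance probability of a decision tree is a nonnegative combination of conjunctions.

\begin{definition}
A \emph{conical $d$-junta} is a nonnegative linear combination of conjunctions of at most $d$ literals.
\end{definition}

G\"o\"os, Lovett, Meka, Watson and Zuckerman \cite{GLMWZ16} related the two objects for $\IP_b$ with $b=\Theta(\log n)$. They proved that for every rectangle and every $d$, the probability of the rectangle given $g^n(x,y)=z$ equals
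\begin{equation}\label{eq:glmwz}
(1\pm2^{-\Theta(b)})\,h(z)\pm2^{-\Theta(db)}
\end{equation}
for some conical $d$-junta $h$. Lifting theorems for several communication classes follow at once. Kothari, Meka and Raghavendra \cite{KMR17} refined the error terms, again for $b=\Theta(\log n)$, and obtained a lifting theorem for nonnegative rank.

\paragraph{Blockwise-dense decompositions.}
Both proofs cut the rectangle into pieces in which a few coordinates are fixed and all other sets of coordinates have high min-entropy. On such a piece, the Fourier coefficient of the output distribution at a set $S$ of unfixed coordinates is at most $2^{-\Omega(b|S|)}$. These bounds are then summed over all $S$, and the sum is small only if $b=\Omega(\log n)$.

\paragraph{Constant-size gadgets?}
The main open problem of \cite{GLMWZ16} asks whether their theorem survives at $b=O(1)$. As they point out, a constant-size gadget can be embedded in most other gadgets at constant cost. Such a theorem would therefore explain, in one statement, tight bounds such as Razborov's for set disjointness \cite{Raz92}. We prove such a theorem.

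\subsection{Our Results}

For $\sigma\in\{0,1,*\}^n$, let $C_\sigma$ be the conjunction that checks the coordinates fixed by $\sigma$, and let $|\sigma|$ be their number. All norms are $L^2$ norms under the uniform distribution.

\begin{theorem}\label{thm:ip}
Let $b\ge5$, let $X=Y=\F_2^b\setminus\{0\}$, and put
\[
\lambda=\lambda_b=\sqrt{(2^{\lfloor b/2\rfloor-1}-1)(2^{\lceil b/2\rceil-1}-1)}\ \ge\ 2^{b/7}.
\]
For $z\in\bits^n$, let $\mu_z$ be uniform on the pairs $(x,y)\in X^n\times Y^n$ with $\IP_b^n(x,y)=z$. Then for all $n$ and all $p\colon X^n\to\R_{\ge0}$, $q\colon Y^n\to\R_{\ge0}$, there are weights $w_\sigma\ge0$ such that for every $z\in\bits^n$,
\begin{equation}\label{eq:main}
\E_{(x,y)\sim\mu_z}[p(x)q(y)]=\sum_\sigma w_\sigma C_\sigma(z)
\qquad\text{and}\qquad
\sum_\sigma\lambda^{|\sigma|}w_\sigma C_\sigma(z)\le\norm p\,\norm q .
\end{equation}
\end{theorem}

The first values are $\lambda_5=\sqrt3$, $\lambda_6=3$ and $\lambda_7=\sqrt{21}$. Taking $p$ and $q$ to be indicators and discarding the wide conjunctions gives the following.

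\begin{corollary}\label{cor:rect}
In the same setting, for every rectangle $R$ and every integer $d\ge0$ there is a conical $d$-junta $h$ with $0\le\mu_z(R)-h(z)\le\lambda_b^{-d-1}$ for all $z$.
\end{corollary}

Compared with \eqref{eq:glmwz}, there is no relation between $b$ and $n$, and there is no multiplicative error. One change to the setting of \cite{GLMWZ16} is forced: if the zero vector is kept, the statement is false for constant $b$ (Section~\ref{sec:limits}). Removing it costs nothing in applications, because a lower bound for a restriction of the gadget is a lower bound for the gadget.

The phenomenon is not special to inner product. Write $2^{-\Delta(g)}$ for the discrepancy of $g$ under the uniform distribution.

\begin{theorem}\label{thm:disc}
Let $g$ be any gadget with $\Delta(g)\ge144$. There are subsets $X,Y$ of its two input sets, and distributions $\mu_0,\mu_1$ on $X\times Y$ supported on $g^{-1}(0)$ and $g^{-1}(1)$, for which the conclusion of Theorem~\ref{thm:ip} holds with $\mu_z=\mu_{z_1}\times\dots\times\mu_{z_n}$ and $\lambda=2^{\Delta(g)/16}$.
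\end{theorem}

The lifting theorems follow. The complexity measures are defined in Section~\ref{sec:measures}.

\begin{theorem}\label{thm:lift}
Let $g$ and $\lambda$ be as in Theorem~\ref{thm:ip} or Theorem~\ref{thm:disc}. For every $n$, every nonconstant partial Boolean function $f$ on $\bits^n$, and all $\eps,\delta\in(0,1)$,
\begin{align*}
\NP^\cc(f\circ g^n)&\ge\NP^\dt(f)\cdot\log\lambda,\\
\WAPP_\eps^\cc(f\circ g^n)&\ge\WAPP_{\eps+\delta}^\dt(f)\cdot\log\lambda-\log(1/\delta),\\
\mathcal C^\cc(f\circ g^n)&\ge\tfrac12\,\mathcal C^\dt(f)\cdot\log\lambda-2
\qquad\text{for }\mathcal C\in\{\SBP,\PostBPP\}.
\end{align*}
\end{theorem}

\begin{theorem}\label{thm:prt}
Let $g$ and $\lambda$ be as above, and let $\eps\in(0,1)$.
\begin{enumerate}
\item If $\lambda\ge4$, as for $\IP_7$, then every search problem $S$ on $\bits^n$ satisfies
$\prt^\cc_\eps(S\circ g^n)\ge\prt^\dt_\eps(S)$.
In particular, $S\circ g^n$ needs $\log\prt^\dt_\eps(S)$ bits of randomized communication at error $\eps$.
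\item If $\lambda>2$, as for $\IP_6$, then every $f\colon\bits^n\to[0,1]$ with $\deg_+(f+\eps)>\deg f$ satisfies
$\mathrm{rank}_+(f\circ g^n)\ge\eps\,(\lambda/2)^{\deg_+(f+\eps)}$.
\end{enumerate}
\end{theorem}

\paragraph{Lifting without a dependence on $n$.}
To our knowledge, the only earlier proofs of the bounds in Theorem~\ref{thm:lift} for general partial functions use gadgets whose size grows with $n$. Our bounds hold in every range of the query complexity, from constant to linear in $n$. They also pass to every gadget that contains one of ours as a submatrix. For example, the nonzero part of $\IP_5$ has $31$ rows, so the index gadget on $31$ positions suffices.

We do not obtain constant-gadget lifting for deterministic or bounded-error decision trees. Those statements require an adaptive simulation of a protocol, whereas our decomposition treats each rectangle separately. For randomized protocols we get the query partition bound, and not the randomized query complexity itself.

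\paragraph{Charging the background measure.}
Our approach has a parallel in the proof by Brown-Cohen and Raghavendra \cite{BR19} that random CSPs are hard for linear programs. They pair an arbitrary nonnegative factor with a truncated planted density, and must show that the result is essentially nonnegative. Two of their choices invite comparison. First, they decompose a factor without assuming anything about its min-entropy, and they measure what is discarded under the \emph{background} distribution. Second, outside the fixed block they get positivity from second moments, through hypercontractivity.

We work with the planted distributions $\mu_z$. The only quantity we attach to a piece $p(x)q(y)$ is $\norm p\norm q$, computed under the uniform background measure. The new step is to build the fixed block one coordinate at a time, using a nonlinear identity that never increases this quantity. Positivity then holds at every $z$. Lemma~\ref{lem:pseudo} states the outcome in the language of pseudocalibration.

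\subsection{Related Work}

Deterministic lifting goes back to Raz and McKenzie \cite{RM99}, and bounded-error lifting is due to G\"o\"os, Pitassi and Watson \cite{GPW20}. Later work reduced the size of the index gadget \cite{LMMPZ22} and allowed any gadget of low discrepancy \cite{CFKMP21,MM22}. For general functions, these theorems need $\Omega(\log n)$ bits per gadget. Beame and Koroth \cite{BK23} showed that the disperser property behind such proofs fails for small index and inner product gadgets.

Constant-size gadgets were known to lift algebraic measures, such as approximate degree \cite{She11,SZ09} and Nullstellensatz degree \cite{PR17}. They also lift measures related to block sensitivity \cite{Zha09,HN12,GP18,ABK21}. These results do not give certificate complexity or conical junta degree for general partial functions.

The closest recent work concerns semidefinite rank. OpenAI's lower bound for the matching polytope \cite{Ope26} averages a factor over constant-size cells, one cell at a time, while tracking a norm. We borrow that outline, including the use of fresh randomness in each coordinate to make a local variance small. Their potential may double in each coordinate, so their theorem is informative when the degree is linear in the number of coordinates. Kothari and Lin \cite{KL26} prove nearly exponential bounds for CSPs by factoring a noisy semidefinite factor. Both papers produce sums of squares, which need not be conical juntas.

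Three further ingredients are adapted from earlier work. The induction in Section~\ref{sec:split} is patterned on the proof of two-function hypercontractivity \cite{OD14}. Random orthogonal subspaces were used as hitting distributions for inner product in \cite{CKLM19}. The random sample in Section~\ref{sec:weak} is inspired by the sparse disjointness protocol of H{\aa}stad and Wigderson \cite{HW07}.

\section{Preliminaries}

\paragraph{Notation.}
Logarithms are in base two, and $a_+=\max(a,0)$, $a_-=\max(-a,0)$. A finite set carries the uniform distribution unless we say otherwise. For a function $p$ we write
\[
\bar p=\E p,\qquad \norm p=(\E p^2)^{1/2},\qquad s_p=\norm{p-\bar p},
\]
so that $\norm p^2=\bar p^2+s_p^2$. For $k\colon X\times Y\to\R$, let $\norm k_\op$ be the maximum of $\E[k(x,y)p(x)q(y)]$ over $\norm p=\norm q=1$. Note that $\norm k_\op\le\norm k$.

For $f\colon\bits^n\to\R$, let $f^{\le d}$ be the part of its Fourier expansion of degree at most $d$. If $f\ge0$, let $\deg_+f$ be the least $d$ for which $f$ is a conical $d$-junta. The product of two conical $d$-juntas is a conical $2d$-junta.

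\subsection{Gadgets and Planted Distributions}

The discrepancy of a gadget $g$ is
\[
2^{-\Delta(g)}=\max_{A,B}\bigl|\E[(-1)^{g(x,y)}1_A(x)1_B(y)]\bigr|.
\]

\begin{definition}
A \emph{planted pair} for $g$ consists of subsets $X,Y$ of its input sets and distributions $\mu_0,\mu_1$ on $X\times Y$, supported on $g^{-1}(0)$ and $g^{-1}(1)$ respectively. For $z\in\bits^n$ we set $\mu_z=\mu_{z_1}\times\dots\times\mu_{z_n}$. For a function $H$ on $X^n\times Y^n$ we set $H_\mu(z)=\E_{\mu_z}H$.
\end{definition}

We say that $H$ has \emph{weight at most $W$} if $H(x,y)=\sum_jc_jp_j(x)q_j(y)$, where $c_j\ge0$, $\sum_jc_j\le W$, and all $p_j,q_j$ take values in $[0,1]$. If a public-coin protocol communicates $c$ bits, then the probability of any given output has weight at most $2^c$.

\subsection{Communication and Query Measures}\label{sec:measures}

Let $F$ be a partial two-party function and $f$ a partial function on $\bits^n$. The measure $\NP^\cc(F)$ is the logarithm of the least number of rectangles that cover $F^{-1}(1)$ and avoid $F^{-1}(0)$. The measure $\NP^\dt(f)$ is the least $d$ such that conjunctions of width at most $d$ cover $f^{-1}(1)$ and avoid $f^{-1}(0)$.

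The next three measures follow \cite{GLMWZ16}. Each is defined by a condition on two nonnegative functions $H^0,H^1$:
\begin{itemize}
\item $\SBP$: $H^1\ge1$ on $1$-inputs, and $H^1\le1/2$ on $0$-inputs.
\item $\WAPP_\eps$: $1-\eps\le H^1\le1$ on $1$-inputs, and $H^1\le\eps$ on $0$-inputs.
\item $\PostBPP$: $H^o\ge1$ and $H^{1-o}\le H^o/2$ on $o$-inputs, for $o\in\bits$.
\end{itemize}
For the communication measure, take a $c$-bit public-coin protocol with outputs in $\{0,1,\bot\}$ and a number $\alpha\in(0,1]$. Let $H^o$ be the probability of output $o$, divided by $\alpha$. The measure is the least value of $c+\log(1/\alpha)$ for which the condition holds. For the query measure, $H^0$ and $H^1$ are conical $d$-juntas and we minimize $d$. The classes $\SBP$ and $\WAPP$ correspond to the corruption bound and the smooth rectangle bound.

Finally, we recall the partition bound of Jain and Klauck \cite{JK10}. A search problem assigns a set of valid outputs to each input. Consider nonnegative functions $H^o$, one for each output $o$, such that at every input $\sum_oH^o=1$ and the valid outputs contribute at least $1-\eps$. Then:
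\begin{itemize}
\item $\prt^\cc_\eps$ is the minimum of $\sum_{o,R}w_{o,R}$, when $H^o=\sum_Rw_{o,R}1_R$ is a nonnegative combination of rectangles.
\item $\prt^\dt_\eps$ is the minimum of $\sum_{o,\sigma}2^{|\sigma|}w_{o,\sigma}$, when $H^o=\sum_\sigma w_{o,\sigma}C_\sigma$ with $w_{o,\sigma}\ge0$.
\end{itemize}
A $c$-bit public-coin protocol with error $\eps$ shows that $\prt^\cc_\eps\le2^c$.

\section{Proof Overview}

We want to understand $\E_{\mu_z}[p(x)q(y)]$ as a function of $z$. Suppose we can write its dependence on $z_1$ as a sum of nonnegative products, some of which ignore $z_1$ while the others are multiplied by a literal of $z_1$. Each product is again a function of Alice's remaining input times a function of Bob's. We can therefore repeat the step on $z_2$, and after $n$ steps we have a nonnegative combination of conjunctions. The difficulty is to keep these conjunctions narrow.

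\paragraph{One coordinate.}
Consider first the XOR gadget. Alice's function is a pair of numbers $P_0,P_1\ge0$, and Bob's is a pair $Q_0,Q_1\ge0$. The bit $z$ decides how the two pairs are matched. By the rearrangement inequality, matching the larger $P$ with the smaller $Q$ gives the smaller of the two possible values. This value is a sum of products, and it does not involve $z$. The other matching exceeds it by $\frac12|P_0-P_1|\,|Q_0-Q_1|$, which is also a product, and only this term needs a literal.

Two features make the identity useful. Sorting a pair does not change its norm. Also, the extra term is small as soon as \emph{either} player's function is nearly constant.

\paragraph{Paying for a literal.}
For XOR alone there is no room to charge a factor $\lambda>1$ for the extra term. The room comes from the larger gadget. Inner product contains many copies of XOR, in which each input bit is represented by an affine subspace. Averaging $p$ over a random such subspace removes most of its variance, and the variance removed pays for the literal. The accounting is exact, so nothing accumulates over the $n$ coordinates.

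A general low-discrepancy gadget need not contain large copies of XOR. There we replace sorting by a random sample of Alice's inputs, which Bob reweights.

\paragraph{Outline of the rest of the paper.}
Section~\ref{sec:split} isolates the one-coordinate property, which we call a splitting, and shows that it implies \eqref{eq:main}. Section~\ref{sec:ip} constructs a splitting for inner product, and Section~\ref{sec:disc} does so for low-discrepancy gadgets. Section~\ref{sec:lift} derives the lifting theorems.

\section{Splittings}\label{sec:split}

Fix a planted pair $(\mu_0,\mu_1)$ on $X\times Y$. Nothing in this section depends on the particular gadget.

\begin{definition}\label{def:split}
A \emph{$\lambda$-splitting} consists of disjoint countable sets $T_*,T_0,T_1$ and, for each of their elements $t$, a weight $\omega_t\ge0$ and maps
\[
\alpha_t\colon\R_{\ge0}^X\to\R_{\ge0},\qquad\beta_t\colon\R_{\ge0}^Y\to\R_{\ge0}.
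\]
For all $p\in\R_{\ge0}^X$, $q\in\R_{\ge0}^Y$ and $z\in\bits$, we require
\begin{align}
\E_{\mu_z}[p(x)q(y)]&=\sum_{t\in T_*\cup T_z}\omega_t\,\alpha_t(p)\,\beta_t(q),\label{eq:s1}\\
\sum_{t\in T_*}\omega_t\alpha_t(p)^2+\lambda\sum_{t\in T_z}\omega_t\alpha_t(p)^2&\le\norm p^2,\label{eq:s2}\\
\sum_{t\in T_*}\omega_t\beta_t(q)^2+\lambda\sum_{t\in T_z}\omega_t\beta_t(q)^2&\le\norm q^2.\label{eq:s3}
\end{align}
We call the terms in $T_*$ \emph{free}, and those in $T_0\cup T_1$ \emph{fixed}.
\end{definition}

The maps need not be linear or continuous. What matters is that $\alpha_t$ sees only $p$, that $\beta_t$ sees only $q$, and that the free terms are the same for both values of $z$.

\begin{proposition}\label{prop:tensor}
Suppose that the planted pair has a $\lambda$-splitting, where $\lambda\ge1$. Then for all $n$ and all nonnegative $p$ on $X^n$ and $q$ on $Y^n$, there are weights $w_\sigma\ge0$ that satisfy \eqref{eq:main} for every $z\in\bits^n$.
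\end{proposition}

\begin{proof}
We use induction on $n$. If $n=0$, then $p$ and $q$ are numbers, and we give the empty conjunction weight $pq$.

Let $n\ge1$, and write $x=(x_1,x')$, $y=(y_1,y')$ and $z=(z_1,z')$. For each index $t$, define nonnegative functions on $X^{n-1}$ and $Y^{n-1}$ by
\[
p_t(x')=\alpha_t\bigl(p(\cdot,x')\bigr),\qquad q_t(y')=\beta_t\bigl(q(\cdot,y')\bigr).
\]
Apply \eqref{eq:s1} for each $(x',y')$ and average over $\mu_{z'}$. This gives
\begin{equation}\label{eq:step}
\E_{\mu_z}[p(x)q(y)]=\sum_{t\in T_*\cup T_{z_1}}\omega_t\E_{\mu_{z'}}[p_t(x')q_t(y')].
\end{equation}
Let $w^t$ be the weights that the induction hypothesis gives for $p_t$ and $q_t$. For $a\in\{0,1,*\}$ and $\tau\in\{0,1,*\}^{n-1}$, set
\[
w_{(a,\tau)}=\sum_{t\in T_a}\omega_tw^t_\tau .
\]
These weights do not depend on $z$. By \eqref{eq:step} they satisfy the identity in \eqref{eq:main}, and in particular they are finite.

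Now fix $z$. Put $\kappa_t=\omega_t$ for $t\in T_*$, and $\kappa_t=\lambda\omega_t$ for $t\in T_{z_1}$. With sums over $t\in T_*\cup T_{z_1}$, the induction hypothesis and Cauchy--Schwarz give
\[
\sum_\sigma\lambda^{|\sigma|}w_\sigma C_\sigma(z)
\le\sum_t\kappa_t\norm{p_t}\norm{q_t}
\le\Bigl(\sum_t\kappa_t\norm{p_t}^2\Bigr)^{1/2}\Bigl(\sum_t\kappa_t\norm{q_t}^2\Bigr)^{1/2}.
\]
Averaging \eqref{eq:s2} over uniform $x'$ shows that $\sum_t\kappa_t\norm{p_t}^2\le\norm p^2$. In the same way, \eqref{eq:s3} bounds the second sum by $\norm q^2$.
\end{proof}

\section{A Splitting for Inner Product}\label{sec:ip}

In this section $X=Y=\F_2^b\setminus\{0\}$ and $N=2^b-1$. For $z\in\bits$, the distribution $\mu_z$ is uniform on the pairs in $X\times Y$ with $\langle x,y\rangle=z$. Bits are added modulo two.

\subsection{The Rearrangement Identity}

\begin{lemma}\label{lem:sort}
For real numbers $P_0,P_1,Q_0,Q_1$ and $z\in\bits$,
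\[
\sum_{\xi\in\bits}P_\xi Q_{\xi+z}
=P_{\max}Q_{\min}+P_{\min}Q_{\max}
+\sum_{\xi\in\bits}(P_\xi-P_{\xi+1})_+\,(Q_{\xi+z}-Q_{\xi+z+1})_+ .
\]
\end{lemma}

\begin{proof}
Relabelling the $Q$'s, we may assume $z=0$. Relabelling both pairs, we may then assume $P_0\ge P_1$. If $Q_0\le Q_1$, the last sum vanishes and both sides equal $P_0Q_0+P_1Q_1$. Otherwise the right side is $P_0Q_1+P_1Q_0+(P_0-P_1)(Q_0-Q_1)$, which again equals $P_0Q_0+P_1Q_1$.
\end{proof}

\subsection{Random Copies of XOR}

Let $k=\lfloor b/2\rfloor-1$ and $\ell=\lceil b/2\rceil-1$, so that $k+\ell=b-2$. Choose a uniformly random ordered basis $e_1,\dots,e_b$ of $\F_2^b$, and let $e_1^*,\dots,e_b^*$ be the dual basis. For $\xi,\eta\in\bits$ define
\[
A_\xi=\xi e_1+e_2+\mathrm{span}(e_3,\dots,e_{k+2}),\qquad
B_\eta=e_1^*+\eta e_2^*+\mathrm{span}(e_{k+3}^*,\dots,e_b^*).
\]
These sets avoid zero and have sizes $2^k$ and $2^\ell$. On $A_\xi\times B_\eta$ the inner product equals $\xi+\eta$. Given $p$ and $q$, let $P_\xi$ be the average of $p$ over $A_\xi$, and let $Q_\eta$ be the average of $q$ over $B_\eta$. Expectations of these quantities are over the basis.

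\begin{lemma}\label{lem:cells}
For all $\xi,\eta$ we have $\E[P_\xi Q_\eta]=\E_{\mu_{\xi+\eta}}[p(x)q(y)]$. Moreover, with $m=2^k$,
\[
\E P_\xi^2=\bar p^2+\frac{N-m}{m(N-1)}\,s_p^2,
\qquad
\E(P_0-P_1)^2=\frac{2N}{m(N-1)}\,s_p^2 .
\]
The same two formulas hold for $Q$ and $q$, with $m=2^\ell$.
\end{lemma}

\begin{proof}
The group $\mathrm{GL}_b(\F_2)$ acts on pairs by $(x,y)\mapsto(Mx,M^{-\mathsf T}y)$. The action is transitive on the support of each $\mu_z$. Indeed, a pair with inner product $1$ equals $(e_1,e_1^*)$ for some basis, and a pair of nonzero vectors with inner product $0$ equals $(e_1,e_2^*)$ for some basis. A random element of $A_\xi\times B_\eta$ has an invariant distribution on the support of $\mu_{\xi+\eta}$, so this distribution is uniform. That proves the first claim.

Over $\F_2$, two distinct nonzero vectors are linearly independent. So two fixed, distinct, nonzero coordinate vectors, read in the random basis, form a uniformly random pair $(x,x')$ of distinct elements of $X$. For such a pair, $p(x)$ has mean $\bar p$ and variance $s_p^2$, and its covariance with $p(x')$ is $-s_p^2/(N-1)$. Since $A_0$ and $A_1$ are disjoint and have $m$ elements each,
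\[
\mathrm{Var}(P_\xi)=\frac{s_p^2}{m}-\frac{m-1}{m}\cdot\frac{s_p^2}{N-1}=\frac{N-m}{m(N-1)}\,s_p^2,
\qquad
\mathrm{Cov}(P_0,P_1)=-\frac{s_p^2}{N-1}.
\]
Both formulas follow. The dual basis is also uniformly random, so the argument applies to $Q$.
\end{proof}

\subsection{The Splitting}

\begin{proposition}\label{prop:ip}
For $b\ge5$, the pair $(\mu_0,\mu_1)$ has a $\lambda_b$-splitting.
\end{proposition}

\begin{proof}
Write $\lambda=\lambda_b=\sqrt{(2^k-1)(2^\ell-1)}$. Choose $c>0$ with $\lambda c^2=2^k-1$, so that $\lambda c^{-2}=2^\ell-1$. Each basis contributes the following terms, and the weight of each term is half the probability of the basis.
\begin{itemize}
\item Two free terms, with $(\alpha,\beta)=(P_{\max},Q_{\min})$ and $(\alpha,\beta)=(P_{\min},Q_{\max})$.
\item For each $\xi,\eta\in\bits$, one term in $T_{\xi+\eta}$, with $\alpha=c\,(P_\xi-P_{\xi+1})_+$ and $\beta=c^{-1}(Q_\eta-Q_{\eta+1})_+$.
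\end{itemize}
All these values are nonnegative. By Lemma~\ref{lem:cells}, $\E_{\mu_z}[pq]=\frac12\E\sum_\xi P_\xi Q_{\xi+z}$. Hence Lemma~\ref{lem:sort} gives \eqref{eq:s1}.

Let $m=2^k$. For either value of $z$, the left side of \eqref{eq:s2} is
\[
\tfrac12\E(P_0^2+P_1^2)+\tfrac12\lambda c^2\E(P_0-P_1)^2
=\bar p^2+\frac{(N-m)+(m-1)N}{m(N-1)}\,s_p^2
=\bar p^2+s_p^2=\norm p^2 .
\]
The same computation with $m=2^\ell$ gives \eqref{eq:s3}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:ip} and Corollary~\ref{cor:rect}]
We have $\lambda_5=\sqrt3\ge2^{5/7}$, and $\lambda_b\ge2^{b/2-2}\ge2^{b/7}$ for $b\ge6$. The theorem now follows from Propositions~\ref{prop:ip} and~\ref{prop:tensor}. For the corollary, let $p$ and $q$ be the indicators of the sides of $R$, and let $h=\sum_{|\sigma|\le d}w_\sigma C_\sigma$. The omitted terms are nonnegative, and at every $z$ they sum to at most $\lambda_b^{-d-1}\norm p\norm q\le\lambda_b^{-d-1}$.
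\end{proof}

\subsection{Limits of the Statement}\label{sec:limits}

\paragraph{The rate is nearly optimal.}
Let $b$ be even, so that $\lambda_b=2^{b/2-1}-1$. Take $n=1$ and a subspace $V$ of dimension $b/2$. Let $p$ and $q$ be the indicators of $V\setminus\{0\}$ and $V^\perp\setminus\{0\}$. The expectation in \eqref{eq:main} vanishes at $z=1$, so all the weight lies on the literal $z=0$. That weight is $(2^{b/2}-1)^2/(N(2^{b-1}-1))$, while $\norm p\norm q=(2^{b/2}-1)/N$. So \eqref{eq:main} forces
\[
\lambda\le\frac{2^{b-1}-1}{2^{b/2}-1}<\lambda_b+\frac32 .
\]

\paragraph{The zero vector must be removed.}
Suppose that we condition on $z$ in the full domain $\F_2^b\times\F_2^b$. Consider the rectangle in which no block of $x$ is zero. Its probability is $(1-\gamma)^{j}$, where $\gamma=2/(2^b+1)$ and $j$ is the number of zeros of $z$. Start from the all-ones string, where the probability is $1$, and flip each bit with probability $1/(d+1)$. On average, a conical $d$-junta keeps at least a $1/e$ fraction of its value. The probability of the rectangle instead drops to $(1-\gamma/(d+1))^n$ on average. So for fixed $b$ and $d$ and large $n$, no approximation of the form \eqref{eq:glmwz} can have small errors.

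\section{Splittings for Low-Discrepancy Gadgets}\label{sec:disc}

We first split any two bounded densities that have uniform marginals and weak correlation. We then find such densities inside every gadget of low discrepancy.

\subsection{Weakly Correlated Pairs}\label{sec:weak}

\begin{lemma}\label{lem:weak}
Let $\mu_0,\mu_1$ have densities $k_0,k_1\colon X\times Y\to[0,3]$ with respect to the uniform distribution. Suppose that both have uniform marginals, and that $\norm{k_z-1}_\op\le\theta$ for $z\in\bits$, where $0<\theta\le1/500$. Then the pair has a $\lambda$-splitting with $\lambda=1/(27\theta)$.
\end{lemma}

\begin{proof}
\emph{Functions of $q$.} Define functions on $X$ by
\[
v_z(x)=\E_y[(k_z(x,y)-1)q(y)],\qquad V(x)=\min\bigl(\bar q,\ |v_0(x)|+|v_1(x)|\bigr).
\]
The marginals are uniform, so $\E v_z=0$, and $v_z$ is unchanged if we replace $q$ by $q-\bar q$. Thus $\norm{v_z}\le\theta s_q$. Since $0\le k_z\le3$, we also have $-\bar q\le v_z\le2\bar q$. It follows that
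\begin{equation}\label{eq:V}
0\le V\le\bar q,\qquad -V\le v_z\le2V,\qquad\norm V\le2\theta s_q .
\end{equation}

\emph{Functions of $p$.} Let $r=p-\bar p$ if $s_p\le\bar p/2$, and let $r=p$ otherwise. Put $u=r_++2r_-$. In the first case, $\E u\le2s_p\le\bar p$ and $\norm u^2\le4s_p^2$. In the second case $u=p$, and $\norm u^2=\bar p^2+s_p^2\le5s_p^2$. So in both cases
\begin{equation}\label{eq:u}
\E u\le\bar p,\qquad\norm r^2\le\norm u^2\le5s_p^2 .
\end{equation}
Because $\E v_z=0$, we have $\E_{\mu_z}[pq]=\bar p\bar q+\E[rv_z]$. Adding and subtracting $\E[uV]$ gives
\begin{equation}\label{eq:three}
\E_{\mu_z}[pq]=\bigl(\bar p\bar q-\E[uV]\bigr)+\E[r_+(V+v_z)]+\E[r_-(2V-v_z)].
\end{equation}
The first summand will supply the free terms, and the other two the fixed terms.

\emph{Free terms.} Draw $J$ from the Poisson distribution of mean $10$, and then draw independent uniform points $x_1,\dots,x_J\in X$. Let $T_*$ be the set of possible sequences, weighted by their probabilities. For real functions $\varphi,\psi$ on $X$, summing over $J$ gives the standard identities
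\begin{gather*}
\E\prod_j\varphi(x_j)=e^{10(\bar\varphi-1)},\qquad
\mathrm{Var}\sum_j\psi(x_j)=10\norm\psi^2,\\
\E\Bigl[\sum_j\psi(x_j)\prod_j\varphi(x_j)\Bigr]=10\,\E[\psi\varphi]\,e^{10(\bar\varphi-1)}.
\end{gather*}
Take $\varphi=1-V/\bar q$, with $\varphi=1$ if $q=0$, and set
\[
\alpha=\bar p-\E u+\frac1{10}\sum_ju(x_j),\qquad
\beta=\bar q\,e^{10(1-\bar\varphi)}\prod_j\varphi(x_j).
\]
Both are nonnegative by \eqref{eq:V} and \eqref{eq:u}. The identities give $\E\alpha=\bar p$, $\E\beta=\bar q$, and
\[
\E[\alpha\beta]=(\bar p-\E u)\,\bar q+\bar q\,\E[u\varphi]=\bar p\bar q-\E[uV].
\]
They also give
\begin{align*}
\E\alpha^2&=\bar p^2+\tfrac1{10}\norm u^2\le\bar p^2+\tfrac12s_p^2,\\
\E\beta^2&=\bar q^2\exp\bigl(10\norm{1-\varphi}^2\bigr)\le\bar q^2+e^{10}\norm V^2\le\bar q^2+\tfrac12s_q^2 .
\end{align*}
In the second line we used $e^{10a}\le1+e^{10}a$ for $a\in[0,1]$, and then $4e^{10}\theta^2\le1/2$.

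\emph{Fixed terms.} Let $c^2=1/(10\lambda)$. For each $x\in X$, the set $T_z$ contains two terms of weight $1/|X|$, with $(\alpha,\beta)$ equal to
\[
\bigl(c\,r_+(x),\ c^{-1}(V+v_z)(x)\bigr)
\qquad\text{and}\qquad
\bigl(c\,r_-(x),\ c^{-1}(2V-v_z)(x)\bigr).
\]
They are nonnegative by \eqref{eq:V}, and now \eqref{eq:three} is exactly \eqref{eq:s1}. Their contribution to \eqref{eq:s2} is $\lambda c^2\norm r^2\le\frac12s_p^2$. The nonnegative functions $V+v_z$ and $2V-v_z$ sum to $3V$, so their contribution to \eqref{eq:s3} is at most
\[
9\lambda c^{-2}\norm V^2\le360\lambda^2\theta^2s_q^2\le\tfrac12s_q^2 .
\]
Adding the free terms proves \eqref{eq:s2} and \eqref{eq:s3}.
\end{proof}

\subsection{Balancing the Gadget}

\begin{lemma}\label{lem:balance}
If $\Delta=\Delta(g)\ge144$, then $g$ has a planted pair that satisfies the hypotheses of Lemma~\ref{lem:weak} with $\theta=17\cdot2^{-\Delta/8}$.
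\end{lemma}

\begin{proof}
Let $\Gamma=(-1)^g$. The sum of the fourth powers of its singular values is
\[
\E[\Gamma(x,y)\Gamma(x,y')\Gamma(x',y)\Gamma(x',y')].
\]
For fixed $x',y'$, the average over $x,y$ is a signed sum of the biases of four rectangles. Hence $\norm\Gamma_\op\le\tau$, where $\tau=(4\cdot2^{-\Delta})^{1/4}$.

\emph{Removing biased rows and columns.} The function giving the row means of $\Gamma$ has norm at most $\tau$. So at most a $\tau$ fraction of the rows have a mean exceeding $\sqrt\tau$ in absolute value, and the same is true of the columns. Delete these rows and columns, and let $X\times Y$ be what remains. From now on all averages and norms refer to $X\times Y$. Every row or column mean is at most $(\sqrt\tau+\tau)/(1-\tau)$ in absolute value, and $\norm\Gamma_\op\le\tau/(1-\tau)$. Both quantities are at most $\eta=2\sqrt\tau$. Note that $\eta\le1/32$ and $7\eta\le\theta\le1/500$.

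\emph{Correcting the marginals.} Fix $z$ and let $s=(-1)^z$. We look for a density
\[
k_z=(1+s\Gamma)(1+h),\qquad h(x,y)=a(x)+c(y),\qquad\bar c=0 .
\]
It vanishes outside $g^{-1}(z)$. Let $\Pi$ be the orthogonal projection onto the space of all functions $h$ of this form. Then $\Pi\phi=\E_y\phi+\E_x\phi-\E\phi$ and $\norm{\Pi\phi}\le\norm{\E_y\phi}+\norm{\E_x\phi}$. The marginals of $k_z$ are uniform exactly when $\Pi k_z=1$, that is, when
\begin{equation}\label{eq:h}
h+s\,\Pi(\Gamma h)=-s\,\Pi\Gamma .
\end{equation}

We have $\E_y(\Gamma h)=a\cdot\E_y\Gamma+\E_y(\Gamma c)$. This function has norm at most $\eta(\norm a+\norm c)\le\sqrt2\,\eta\norm h$, because $\norm h^2=\norm a^2+\norm c^2$. The same bound holds for $\E_x(\Gamma h)$. Thus $\norm{\Pi(\Gamma h)}\le3\eta\norm h$. Also $\norm{\Pi\Gamma}\le2\eta$. So \eqref{eq:h} has a solution with
\[
\norm h\le\frac{2\eta}{1-3\eta}\le3\eta .
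\]

\emph{Checking the bounds.} For each $x$, the condition $\E_yk_z=1$ reads
\[
(1+s\E_y\Gamma)\,a(x)=-s\E_y\Gamma-\E_y[(1+s\Gamma)c].
\]
Hence $|a(x)|\le(\eta+2\norm c)/(1-\eta)\le8\eta$. The column conditions give $|c(y)|\le8\eta$ in the same way. Therefore $|h|\le1/2$ everywhere, and $0\le k_z\le3$. Finally, $k_z-1=s\Gamma+(1+s\Gamma)h$, so $\norm{k_z-1}_\op\le\eta+2\norm h\le7\eta\le\theta$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:disc}]
Lemmas~\ref{lem:balance} and~\ref{lem:weak} give a splitting with parameter $2^{\Delta/8}/459\ge2^{\Delta/8-9}\ge2^{\Delta/16}$. Decreasing the parameter preserves Definition~\ref{def:split}. Now apply Proposition~\ref{prop:tensor}.
\end{proof}

\section{Proof of the Lifting Theorems}\label{sec:lift}

Fix a gadget $g$, a planted pair and a number $\lambda>1$ as in Theorem~\ref{thm:ip} or Theorem~\ref{thm:disc}. We restrict all protocols, rectangles and matrices to $X^n\times Y^n$. The distribution $\mu_z$ is supported on pairs with $g^n(x,y)=z$. So a linear inequality that holds for $H$ on all such pairs also holds for $H_\mu$ at $z$.

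\begin{lemma}\label{lem:transfer}
If $H$ has weight at most $W$, then $H_\mu=\sum_\sigma w_\sigma C_\sigma$ with $w_\sigma\ge0$, and the following hold.
\begin{enumerate}
\item For every integer $d\ge0$, the conical $d$-junta $h_d=\sum_{|\sigma|\le d}w_\sigma C_\sigma$ satisfies $0\le H_\mu-h_d\le W\lambda^{-d-1}$.
\item $\sum_\sigma(\lambda/2)^{|\sigma|}w_\sigma\le W$.
\end{enumerate}
\end{lemma}

\begin{proof}
Apply \eqref{eq:main} to each product in $H$ and add the results. This gives $\sum_\sigma\lambda^{|\sigma|}w_\sigma C_\sigma(z)\le W$ for all $z$, which implies the first item. Averaging the same inequality over uniform $z$ gives the second.
\end{proof}

The function $H_\mu^{\le d}$ is the pairing of $H$ with the planted density after that density is truncated to degree $d$ in $z$. It is thus the analogue of the pseudocalibrated quantity in \cite{BR19}. The next lemma shows that it is nearly nonnegative at every point. The way the error term is absorbed follows \cite{KMR17}.

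\begin{lemma}\label{lem:pseudo}
If $\lambda>2$ and $H$ has weight at most $W$, then $H_\mu^{\le d}+W(2/\lambda)^{d+1}$ is a conical $d$-junta.
\end{lemma}

\begin{proof}
We have $H_\mu^{\le d}=h_d+e$, where $e=\sum_{|\sigma|>d}w_\sigma C_\sigma^{\le d}$. The Fourier coefficients of a conjunction have absolute values summing to $1$. By the second item of Lemma~\ref{lem:transfer},
\[
\sum_S|\hat e(S)|\le\sum_{|\sigma|>d}w_\sigma\le W(2/\lambda)^{d+1}.
\]
For each character $\chi_S$ with $|S|\le d$, the function $|\hat e(S)|+\hat e(S)\chi_S$ is nonnegative and depends on at most $d$ variables, so it is a conical $d$-junta. Summing these functions and adding $h_d$ proves the lemma.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:lift}]
\emph{Nondeterminism.} Suppose that $M$ rectangles cover the $1$-inputs of $f\circ g^n$ and avoid its $0$-inputs. Let $f(z)=1$. Some rectangle $R$ of the cover has $\mu_z(R)\ge1/M$. Apply \eqref{eq:main} to $R$. Among the conjunctions of positive weight that $z$ satisfies, let $C_\sigma$ be a narrowest one. Then $\lambda^{|\sigma|}\mu_z(R)\le1$, so $|\sigma|\le\log M/\log\lambda$. Every $z'$ that satisfies $C_\sigma$ has $\mu_{z'}(R)\ge w_\sigma>0$, and hence is not a $0$-input of $f$. Thus $\NP^\dt(f)\le\log M/\log\lambda$.

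\emph{The other three measures.} Let $H^0,H^1$ witness a communication cost $K$. Each of them has weight at most $2^K$, and $H^0_\mu,H^1_\mu$ satisfy the same defining condition with respect to $f$. Given $\delta$, put
\[
d=\Bigl\lfloor\frac{K+\log(1/\delta)}{\log\lambda}\Bigr\rfloor .
\]
By Lemma~\ref{lem:transfer} there are conical $d$-juntas $h^o$ with $H^o_\mu-\delta\le h^o\le H^o_\mu$.

For $\WAPP_\eps$, the function $h^1$ lies in $[1-\eps-\delta,1]$ on $1$-inputs and is at most $\eps$ on $0$-inputs. So $\WAPP^\dt_{\eps+\delta}(f)\le d$.

For $\SBP$ and $\PostBPP$, take $\delta=1/4$ and consider the conical $2d$-juntas $(\frac43h^o)^2$. In the case of $\SBP$, the function $(\frac43h^1)^2$ is at least $1$ on $1$-inputs and at most $4/9$ on $0$-inputs. In the case of $\PostBPP$, on an $o$-input we have $h^o\ge\frac34H^o_\mu\ge\frac34$ and $h^{1-o}\le\frac12H^o_\mu\le\frac23h^o$. So $(\frac43h^o)^2\ge1$ and $(\frac43h^{1-o})^2\le\frac49(\frac43h^o)^2$. In both cases the query measure is at most $2d\le2(K+2)/\log\lambda$.
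\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:prt}]
For the first item, take an optimal solution $(H^o)$ for $\prt^\cc_\eps(S\circ g^n)$. The functions $H^o_\mu$ sum to $1$ at every $z$, and the valid outputs contribute at least $1-\eps$. Write each $H^o_\mu$ as a combination of conjunctions by Lemma~\ref{lem:transfer}. Since $\lambda/2\ge2$, the resulting cost $\sum_{o,\sigma}2^{|\sigma|}w_{o,\sigma}$ is at most $\prt^\cc_\eps(S\circ g^n)$.

For the second item, write $H=f\circ g^n$ as a sum of $r=\mathrm{rank}_+(f\circ g^n)$ nonnegative matrices of rank one. Each has entries at most $1$, so its two factors can be rescaled to take values in $[0,1]$. Thus $H$ has weight at most $r$, and $H_\mu=f$. Let $d=\deg_+(f+\eps)-1$, which is at least $\deg f$. By Lemma~\ref{lem:pseudo}, the function $f+r(2/\lambda)^{d+1}$ is a conical $d$-junta. But $f+\eps$ is not one, so $r(2/\lambda)^{d+1}>\eps$.
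\end{proof}

\end{document}
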